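\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\def\D{\Delta}
\def\e{\varepsilon}
\def\om{\omega}
\def\bc{\mathbb C}
\def\bp{\mathbb P}
\def\bz{\mathbb Z}
\def\ddc{dd^c}
\def\Kob{\mathrm{Kob}}
\def\dist{\mathrm{dist}}

\title{The Bloch Principle at the Exceptional Set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\noindent{\scriptsize We describe how Kobayashi's metric degenerates along the rational and elliptic curves of a surface of general type. Algebraic discs of bounded degree compute it up to an arbitrarily small power of the distance to these curves, and its order of vanishing can be irrational.}

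\subsection*{Introduction}

Bloch's principle predicts that a theorem restricting entire curves comes from a theorem about discs. Its model is the work of Bloch, \cite{B}, and Cartan, \cite{C}, on complements of hyperplanes, and Brody's lemma, \cite{Br}, proves it for compact manifolds without entire curves. The difficult case is that of a non-empty exceptional set. For a smooth projective surface $X$ of general type the relevant hypothesis is,

\smallskip
\noindent{\bf Infinito} {\it There are finitely many rational and elliptic curves on $X$, and their union $Z$ contains every non-constant entire curve.}
\smallskip

\noindent This holds when $c_1^2>c_2$, \cite{M1}, and, by Theorem 1.1 of the recent preprint \cite{GHX} of Guo, Hou and Xie, it holds on every surface of general type. We keep it as a hypothesis, so that no proof below depends on that preprint.

From this hypothesis and a theorem of Duval, \cite{Du}, McQuillan, \cite{M2}, deduced that discs which do not tend to $Z$ subconverge to discs with bubbles. In particular Kobayashi's pseudo-metric,
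$$\Kob(v)=\inf\{1/|\lambda| : f:\D\to X,\ f'(0)=\lambda v\},$$
is a metric off $Z$. The quantitative half of the principle, taken up in the last section of \cite{M2}, is to find how it degenerates on $Z$. Near a smooth point of $Z=\{x=0\}$, with $y$ a second coordinate, McQuillan's lower bound is $|dx|+|x||dy|$ up to logarithmic factors. A coordinate free measure of the degeneration is
$$L(q)=\sup\{\|f'(0)\| : f:\D\to X,\ f(0)=q\},$$
the reciprocal of the least value of $\Kob$ on unit vectors at $q$, and his bound gives $L\ll |x|^{-1-\e}$.

The true behaviour is rather different. To state it, let $\Kob_n$ be defined like $\Kob$, but using only algebraic discs of degree at most $n$, \ref{d:alg}. This is a semi-algebraic function on the tangent bundle.

\smallskip
\noindent{\bf Main Theorem} {\it Let $X$ be a minimal surface of general type satisfying Infinito.

\smallskip
\noindent{\em (a) (\ref{c:schottky})} For every $\e>0$ there is an $n$ such that, off $Z$,
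$$\Kob\leq \Kob_n\ll \dist(\cdot,Z)^{-\e}\,\Kob .$$
If $v(t)$ is a holomorphic arc of tangent vectors, non-zero and based off $Z$ for $t\neq0$, then $\Kob(v(t))=|t|^{\gamma+o(1)}$. The order $\gamma$ is the supremum of the orders achieved by holomorphic families of discs, \ref{d:wedge}.

\smallskip
\noindent Further, let $p$ be a smooth point of $Z$, let $C$ be the component through it, with local equation $x$, and put $\kappa=K_X\cdot C$. Then near $p$:

\smallskip
\noindent{\em (b) (\ref{p:normal})} If $\kappa>0$, then $\Kob(v)\gg |dx(v)|$.

\smallskip
\noindent{\em (c) (\ref{p:elliptic})} If $C$ is elliptic, then $L\asymp\sqrt{\log(1/|x|)}$.

\smallskip
\noindent{\em (d) (\ref{p:rational})} If $C$ is rational, then for some $c>0$ and every $\e>0$,
$$|x|^{-c}\ll L\ll |x|^{-\frac1{\kappa+1}-\e}.$$
One may take $c=1/(\kappa+2)$ if the normalisation of $C$ is immersed.

\smallskip
\noindent{\em (e) (\ref{p:cusp}, \ref{e:cusp})} If the connected component of $Z$ containing $C$ is a cycle of rational curves, then $L\asymp|x|^{-1/w}$, where $w$ is an explicit quadratic irrational. For each $\kappa\geq0$ the numbers $w$ which occur are dense in $[\kappa+1,\kappa+2]$.}
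\smallskip

Part (b) removes the logarithmic factor which \cite{M2} suspected to be superfluous. By (e) both exponents in (d) are optimal, and the order of vanishing along $C$ depends on curves which do not even meet $C$. For a rational curve with one node and $\kappa=1$, meeting no other component of $Z$, it is $(3-\sqrt5)/2$. A semi-algebraic function behaves like a rational power along a semi-algebraic arc. Hence in cases (c) and (e) the Kobayashi metric is not comparable to any semi-algebraic metric, and one cannot take $\e=0$ in (a).

That algebraic curves of unbounded degree compute $\Kob$ is a theorem of Demailly, Lempert and Shiffman, \cite{DLS}. The point of (a) is that one degree suffices all the way up to $Z$. Its second assertion says that the order of the complex metric is computed by non-archimedean discs, in the spirit of \cite{Ch}.

The lower bounds for $\Kob$ start from a pointwise form of the Main Lemma of \cite{M2}, which is there an inequality between intersection numbers of currents.

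\smallskip
\noindent{\bf Main Lemma} (\ref{p:main}) {\it Let $D$ be a simple normal crossing divisor on a smooth projective surface $(Y,\om)$, let $\theta$ represent $c_1(K_Y)$, and let $\e>0$. There is a hermitian pseudo-metric $h$, degenerating to at most first order along $D$, such that
$$\ddc\log\|f'\|_h^2\geq f^*(\theta-\e\om)$$
for non-constant discs $f$ which are close to $D$ and not contained in it.}
\smallskip

With Duval's theorem this gives a Schottky inequality: the characteristic of a disc is bounded by a multiple of $\log(1/\dist(f(0),Z))$. That inequality is in substance contained in \cite[\S2.3]{M2}, and the use we make of it is what is new. It implies that a disc has bounded area once its radius is cut by a small power of the distance to $Z$, and discs of bounded area can be made algebraic of bounded degree. For the latter we divide by a discriminant, an idea familiar from Artin approximation and from \cite{Dr}.

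We do not prove Bloch's principle in dimension three or more, which is the main problem left by \cite{M2}. Everything in \S1 is valid in all dimensions, and gives (a) for any projective manifold with a Schottky inequality. Our proof of that inequality, however, uses Gauss--Bonnet on the components of $D$, and is confined to surfaces.

\section{Nevanlinna theory}

\subsection{Area and characteristic}

Throughout this section $X\subset\bp^N$ is a connected projective manifold and $Z\subset X$ is a proper Zariski closed subset. Norms and distances refer to the Fubini--Study form $\om$, for which lines have area $1$, and $\ddc\log|z|^2$ is the Dirac mass. We put
$$\ell(q)=1+\log^+\bigl(1/\dist(q,Z)\bigr).$$
A disc is a holomorphic map $f:\D\to X$ from the unit disc. The letters $c$, $M$ and the symbols $\ll$, $\asymp$ stand for positive constants independent of the disc. For a $(1,1)$-form $\theta$ we write
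$$a(t)=\int_{\D(t)}f^*\om,\qquad T_\theta(r)=\int_0^r\frac{dt}t\int_{\D(t)}f^*\theta=\int\log^+\frac r{|z|}\,f^*\theta,\qquad T=T_\om .$$
In particular,
\begin{equation}\label{e:area}
a(t)\log(r/t)\leq T(r)\qquad(t<r).
\end{equation}
By Jensen's formula, changing a smooth closed $\theta$ within its class changes $T_\theta$ by $O(1)$. If $\theta$ represents an effective divisor $E$, with tautological section $s_E$, the same formula gives
\begin{equation}\label{e:jensen}
T_\theta(r)\geq\log\|s_E(f(0))\|-O(1).
\end{equation}

\begin{lem}\label{l:small}
If $a(t)\leq1/2$, then $\|f'\|\ll1/t$ on $\D(t/2)$, and $T(t)\ll1$. This applies to $t=re^{-2T(r)}$ for any $r<1$.
\end{lem}
\begin{proof}
If the derivative bound failed, Brody's reparametrisation would give a non-constant entire curve of area at most $1/2$. An entire curve of finite area is rational, so its area is an integer, which is absurd. The bound on $T(t)$ follows, and the last assertion is \eqref{e:area}.
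\end{proof}

\begin{fact}[Duval, \cite{Du}]\label{f:duval}
Take a sequence of closed discs in a compact complex manifold whose boundary lengths are negligible compared with their areas. If a limit of the currents of integration, each divided by its area, has mass on a compact set, then that set meets a non-constant entire curve.
\end{fact}

This lets us ignore curvature away from $Z$.

\begin{prop}\label{p:landau}
Suppose that $Z$ contains every non-constant entire curve. Let $\theta$ be a smooth closed $(1,1)$-form, $h$ a continuous hermitian pseudo-metric which is positive off $Z$, and $\chi\geq0$ a continuous function with compact support in $X\setminus Z$. Suppose that every non-constant disc not contained in $Z$ satisfies
$$\ddc\log\|f'\|_h^2\geq f^*(\theta-\chi\om).$$
Then for each $\e>0$ there is an $M$ with the following property. For every such disc and all $1/4\leq r<R<1$, there is $r'\in(r,R)$ with
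\begin{equation}\label{e:landau}
\log\|f'(0)\|_h+T_\theta(r')\leq\e T(r')+M\log\frac{2+T(R)}{R-r}.
\end{equation}
\end{prop}
\begin{proof}
Let $l(t)$ be the length of $f(\partial\D(t))$. For some $M$ we have
$$\int_{\D(t)}f^*(\chi\om)\leq\frac\e2a(t)+Ml(t),$$
since a sequence of discs violating this with $M\to\infty$ would, by \ref{f:duval}, produce an entire curve meeting the support of $\chi$. By Cauchy--Schwarz $l^2\ll ta'$, so the right hand side is at most $\e a+M'ta'/a$. Integrate against $dt/t$ over the range where $a\geq1/2$, and use \ref{l:small} on the rest. This gives
$$T_{\chi\om}(r')\leq\e T(r')+M\log(2+a(r')).$$
By Jensen's formula, $\log\|f'(0)\|_h+T_\theta(r')-T_{\chi\om}(r')$ is at most the mean of $\log\|f'\|_h$ on $|z|=r'$. As $h\ll\om$, this mean is at most $\frac12\log a'(r')+O(1)$. Finally, let $r''=(r+R)/2$. Then $a(r'')\ll T(R)/(R-r)$ by \eqref{e:area}, and some $r'\in(r,r'')$ has $a'(r')\leq2a(r'')/(R-r)$.
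\end{proof}

\begin{defn}
We say that $X$ satisfies {\em Schottky's inequality modulo $Z$} if $T(1/2)\ll\ell(f(0))$ for all discs with $f(0)\notin Z$.
\end{defn}

By \ref{l:small} this implies
\begin{equation}\label{e:poly}
\log L\leq M\ell ,
\end{equation}
with $L$ as in the introduction.

\begin{prop}\label{p:schottky}
In \ref{p:landau} suppose further that $h\geq e^{-M\ell}\om$, and that the class of $\theta$ is the sum of an ample class and an effective real divisor supported in $Z$. Then Schottky's inequality holds modulo $Z$.
\end{prop}
\begin{proof}
By \eqref{e:jensen}, $T_\theta\geq2cT-M\ell(f(0))$. Take $\e=c$ in \eqref{e:landau}, and put $B=\ell(f(0))+\log^+(1/\|f'(0)\|)$. Since $T$ increases and the logarithm is sublinear,
$$T(r)\leq\tfrac12T(R)+MB+M\log\frac1{R-r}.$$
Iterating this over the radii $0.95-0.05\cdot2^{-j}$, $j\geq0$, gives $T(0.9)\ll B$.

It remains to remove the derivative from $B$. Let $d=\min\{1,\dist(f(0),Z)\}$, and let $z_0$ be a point of least modulus in $|z|\leq1/2$ with $\|f'(z_0)\|\geq d$. If there is none then $T(1/2)\ll1$. Otherwise $\dist(f(z_0),Z)\geq d/2$. Let $\alpha$ be an automorphism of $\D$ with $\alpha(0)=z_0$. By the first step the characteristic of $f\circ\alpha$ at radius $0.9$ is $\ll\ell(f(0))$.

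The region $|z|<|z_0|$ contributes $O(1)$ to $T(1/2)$. On $|z_0|\leq|z|\leq1/2$ the point $\zeta=\alpha^{-1}(z)$ satisfies $|\zeta|\leq\min\{4/5,8|z|/3\}$, so that $\log(1/2|z|)\ll\log(0.9/|\zeta|)$. The proposition follows.
\end{proof}

\subsection{Algebraic discs}

Let $\hat X\subset\bc^{N+1}$ be the affine cone over $X$, and $e$ its dimension.

\begin{defn}\label{d:alg}
A disc is {\em algebraic of degree at most $n$} if it is the projectivisation $[G]$ of a holomorphic map $G:\D\to\hat X$ with $G(0)\neq0$, each coordinate of which satisfies a non-zero polynomial equation $P_j(z,G_j(z))=0$ of degree at most $n$. Restricting the infimum in the definition of $\Kob$ to such discs defines $\Kob_n$.
\end{defn}

We deform discs by means of a finite projection.

\begin{lem}\label{l:lift}
Let $q\in\hat X\setminus0$. There are a linear map $\Pi:\bc^{N+1}\to\bc^e$ which is finite on $\hat X$, a polynomial $\delta$ on $\bc^e$ with $\delta(\Pi q)\neq0$, and constants $b,c>0$, such that $\Pi|_{\hat X}$ is \'etale over $\delta\neq0$ and the following holds. Let $F:U\to\hat X$ and $\xi:U\to\bc^e$ be holomorphic maps from a connected manifold, with $\delta(\Pi F)\not\equiv0$ and $|\xi|\leq c(1+|F|)^{-b}$. Then there is a holomorphic $G:U\to\hat X$ with
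$$\Pi G=\Pi F+\delta(\Pi F)\,\xi,\qquad|G-F|\ll(1+|F|)^b|\xi| .$$
\end{lem}
\begin{proof}
By Bertini, a general linear space of complementary dimension through $[q]$ meets $X$ transversally. Project from a hyperplane of this space which misses $X$. The resulting $\Pi$ is finite on $\hat X$, with $|\Pi F|\asymp|F|$, and it is an unramified covering off a hypersurface $\delta=0$ which avoids $\Pi q$. Replacing $\delta$ by a power, we may suppose that $\delta$ times the lift to $\hat X$ of any constant vector field on $\bc^e$ has polynomial coefficients.

For $0\leq s\leq1$ put $x_s=\Pi F+s\delta(\Pi F)\xi$. If $b$ is large and $c$ is small, then $|x_s-x_0|\leq1$ and $|\delta(x_s)-\delta(x_0)|\leq\frac12|\delta(x_0)|$. So, where $\delta(\Pi F)\neq0$, the homotopy $x_s$ lifts to a homotopy $F_s$ of holomorphic maps starting at $F$. By the choice of $\delta$, $|\partial F_s/\partial s|\ll(1+|F|)^b|\xi|$. The map $G=F_1$ is locally bounded, so it extends to $U$.
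\end{proof}

\begin{prop}\label{p:alg}
For every $A$ there is an $n$ such that, for any disc $f$ of area at most $A$, some algebraic disc $g$ of degree at most $n$ has $g(0)=f(0)$ and $g'(0)=f'(0)/n$.
\end{prop}
\begin{proof}
Suppose that $f_k$ has area at most $A$ and that the assertion fails for $f_k$ with $n=k$. Multiplying a lift by a unit, we find lifts $F_k:\D\to\hat X\setminus0$ with
$$\log|F_k(z)|=\int_\D\log|z-\zeta|\,f_k^*\om(\zeta).$$
This is at most $A\log2$, and its mean on $|z|=1/2$ is at least $-A\log2$. So a subsequence converges locally uniformly to some $F\not\equiv0$.

Choose $\Pi,\delta$ as in \ref{l:lift} with $\delta(\Pi F)\not\equiv0$, and $r<1/3$ such that $\delta(\Pi F)$ has no zero in $0<|z|\leq3r$. For large $k$ we have $\delta(\Pi F_k)=Q_ku_k$ on $\D(3r)$. Here $Q_k$ is a monic polynomial of fixed degree whose roots tend to $0$, and $|u_k|$ is bounded below uniformly in $k$. Weierstrass division gives
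$$\Pi F_k=R_k+z^2Q_kH_k,$$
with $R_k$ polynomial of bounded degree and $H_k$ uniformly bounded on $\D(2r)$.

Let $H_k^\flat$ be the Taylor polynomial of $H_k$ of a large fixed degree. Then
$$\xi_k=z^2u_k^{-1}(H_k^\flat-H_k)$$
is small enough on $\D(r)$ for \ref{l:lift} to apply, for all large $k$. We obtain $G_k:\D(r)\to\hat X$ with $G_k-F_k=O(z^2)$, such that $\Pi G_k=R_k+z^2Q_kH_k^\flat$ is polynomial of bounded degree. The coordinates on $\hat X$ are integral over those of $\bc^e$. Hence $z\mapsto[G_k(z/k)]$ is, for $k>1/r$, an algebraic disc of bounded degree with derivative $f_k'(0)/k$. This contradicts the choice of $f_k$.
\end{proof}

\begin{cor}\label{c:alg}
If Schottky's inequality holds modulo $Z$, then for every $\e>0$ there is an $n$ with $\Kob\leq\Kob_n\ll e^{\e\ell}\,\Kob$ off $Z$.
\end{cor}
\begin{proof}
Given $f$, put $\rho=\frac12e^{-\e\ell(f(0))}$. By \eqref{e:area} the disc $f(\rho z)$ has area at most $M/\e$. Apply \ref{p:alg} to it.
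\end{proof}

\subsection{Orders along arcs}

We use the standard properties of semi-algebraic and globally subanalytic sets, for which see \cite{DM}.

\begin{fact}\label{f:semialg}
Fix $n$. The pairs $(P,v)$ such that $v$ is the derivative at $0$ of an algebraic disc with equations $P=(P_j)$ of degree at most $n$ form a semi-algebraic set. In particular $\Kob_n$ is semi-algebraic.
\end{fact}
\begin{proof}
Remove from $\D$ the finitely many points over which $\{P_j=0\}$ is not an unramified covering. Over the rest, the graph of $G_j$ is a connected component of $\{P_j=0\}$. By Hardt's triviality theorem these components belong, as $P_j$ varies, to finitely many semi-algebraic families. It is a first order condition on a choice of components that their closures be the graphs of the coordinates of a holomorphic map $G:\D\to\hat X$ with $G(0)\neq0$ and $[G]'(0)=v$.
\end{proof}

Now let $v(t)$ be a germ at $t=0$ of a holomorphic map to the tangent bundle of $X$, non-zero and based off $Z$ for $t\neq0$. The following name is borrowed from \cite{LJ}.

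\begin{defn}\label{d:wedge}
Let $b\in\bz$ and let $d$ be a positive integer. A {\em wedge of order $b/d$} along $v$ is a holomorphic germ $G:(\bc^2,0)\to\hat X$ such that, for small $s\neq0$, we have $G(0,s)\neq0$ and the map $z\mapsto[G(z,s)]$ has derivative $s^{-b}v(s^d)$ at $z=0$. Let $\gamma(v)$ be the supremum of the orders of the wedges along $v$.
\end{defn}

\begin{prop}\label{p:order}
If Schottky's inequality holds modulo $Z$, then $\gamma(v)$ is finite, and $\Kob(v(t))=|t|^{\gamma(v)+o(1)}$ as $t\to0$.
\end{prop}
\begin{proof}
We have $\ell\ll\log(1/|t|)$ along the arc, so the ratio $\log\Kob(v(t))/\log|t|$ is bounded, by \eqref{e:poly}. A wedge of order $b/d$ gives $\Kob(v(t))\ll|t|^{b/d}$, so the lower limit of the ratio is at least $\gamma(v)$. Let $\beta$ be a rational number less than the upper limit. It suffices to find a wedge of order at least $\beta$.

By \ref{c:alg} there is an $n$ such that $\Kob_n(v(t))<|t|^\beta$ for a sequence $t\to0$. Consider the triples $(t,\lambda,P)$ with $t\neq0$ small, $|\lambda|\geq|t|^{-\beta}$, and $(P,\lambda v(t))$ in the set of \ref{f:semialg}. They form a globally subanalytic set. By curve selection and Puiseux's theorem there are meromorphic germs $t(s),\lambda(s),P(s)$, with $t(0)=0$, which lie in this set for small real $s>0$. For each such $s$ choose a corresponding map $G_s:\D\to\hat X$.

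Replace each $P_j$ by its square-free part as a polynomial in its second variable. Its leading coefficient times its discriminant is a power of $s$ times a function of $(z,s)$ which does not vanish identically on $s=0$. So there are an annulus $W\subset\D$ centred at $0$, and a small punctured disc $S$, such that the roots of every $P_j$ form an unramified covering of $W\times S$. Replace $s$ by a root of itself, so that the loop in $S$ acts trivially. Then each section over a slice $W\times\{s\}$ extends to one of finitely many sections over $W\times S$.

Consequently one holomorphic map $G$ on $W\times S$ agrees with $G_s$ for a sequence $s\to0$. It is bounded by a power of $1/|s|$, so after multiplication by a power of $s$ it is holomorphic across $s=0$. Its negative Laurent coefficients in $z$ vanish along the sequence, hence identically, and $G$ extends to a neighbourhood of $(0,0)$. For the same reason $G$ takes values in $\hat X$, $G(0,s)\neq0$ for small $s\neq0$, and $[G(\cdot,s)]$ has derivative $\lambda(s)v(t(s))$.

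Change the parameter so that $t=s^d$, and multiply $z$ by a unit so that $\lambda=s^{-b}$. Then $G$ is a wedge, and $b/d\geq\beta$.
\end{proof}

\section{Algebraic surfaces}

\subsection{Cone metrics}

\begin{prop}\label{p:main}
Let $(Y,\om)$ be a smooth projective surface, $D=\sum D_i$ a simple normal crossing divisor, $\theta$ a smooth representative of $c_1(K_Y)$, and $\e>0$. There are a continuous hermitian pseudo-metric $h$, and a continuous function $\chi\geq0$ with compact support in $Y\setminus D$, such that:
\begin{enumerate}
\item[(a)] $h\gg\|s_D\|^2\om$, and $h\gg|x|^{2\e}|dx|^2$ near a smooth point of $D=\{x=0\}$.
\item[(b)] $\ddc\log\|f'\|_h^2\geq f^*(\theta-\e\om-\chi\om)$ for every non-constant disc not contained in $D$.
\end{enumerate}
\end{prop}
\begin{proof}
Metricise the tautological section $s_i$ of $D_i$ so that $\|s_i\|\leq1$. Let $\theta_i$ be the Chern form, and $\theta_D=\sum\theta_i$. Let $n_i$ be the number of nodes of $D$ on $D_i$, and fix an integer $m\geq\max\{2,1/\e\}$ with
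\begin{equation}\label{e:m}
n_i/m<\frac\e2\int_{D_i}\om\qquad\text{for all }i.
\end{equation}
Regard $Y$ as an orbifold, with charts obtained by taking $m$th roots of the local equations of the $D_i$. Until the last paragraph of the proof, smoothness and tangent vectors refer to these charts.

The function $q_i=\|s_i\|^{2/m}$ is smooth, and
$$\ddc q_i=\beta_i-\frac{q_i}m\theta_i,\qquad\beta_i=\frac{dq_i\wedge d^cq_i}{q_i}.$$
The form $\beta_i$ is smooth and semi-positive, and at a point of $D_i$ its kernel is the tangent line to $D_i$. So for small $\tau>0$ the form $\om_m=\om+\tau\sum\ddc q_i$ is an orbifold K\"ahler metric, with $\om_m\geq\om/2$.

Let $\mathcal P$ be the compact space of tangent directions of the orbifold. By Gauss's equation there is a continuous function $k$ on $\mathcal P$, a negative multiple of the holomorphic sectional curvature, such that
\begin{equation}\label{e:gauss}
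\ddc\log\|g'\|_{\om_m}^2\geq k(g')\,g^*\om_m
\end{equation}
for every immersed curve $g$, with equality if $g$ is totally geodesic. In a chart, $D_i$ is the fixed locus of an isometry of order $m$, so it is totally geodesic. Gauss--Bonnet and adjunction therefore give
$$\int_{D_i}k\,\om_m=(K_Y+D)\cdot D_i-n_i/m.$$

We first deal with directions tangent to $D$. Put $\theta'=\theta+\theta_D-\frac\e2\om$. By \eqref{e:m}, $k\om_m-\theta'$ has positive integral on $D_i$. So there is a smooth function $\varphi_i$ on the orbifold $D_i$ with $\theta'+\ddc\varphi_i<k\om_m$.

We can make all the $\varphi_i$ take one and the same value at all nodes. Indeed, let $u$ be a coordinate on $D_i$ centred at a node, and cut off $\log(|u|^2+\sigma)$ by a fixed bump function. The $\ddc$ of the result is bounded below uniformly in $\sigma\in(0,1]$. Subtracting a small fixed multiple of it from $\varphi_i$ preserves the strict inequality, and by the choice of $\sigma$ raises the value at the node by any amount we wish. The $\varphi_i$ are then the restrictions of one smooth function $\varphi$ on $Y$. By continuity,
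\begin{equation}\label{e:tangent}
k\om_m-\ddc\varphi>\theta'
\end{equation}
on an open neighbourhood $\mathcal U\subset\mathcal P$ of the directions tangent to the $D_i$.

For the remaining directions put $\psi_\sigma=\sum\sqrt{q_i+\sigma^2}$. Direct calculation gives
$$\ddc\psi_\sigma\geq\sum_i\frac{\beta_i}{4\sqrt{q_i+\sigma^2}}-M\om,$$
with $M$ independent of $\sigma$. Let $\eta=\e/2M$. The directions based on $D$ and lying outside $\mathcal U$ form a compact set, and each of them has $q_i=0$ and $\beta_i>0$ for some $i$. So the sum tends to infinity uniformly on this set as $\sigma\to0$. For small $\sigma$ it follows that
\begin{equation}\label{e:all}
k\om_m+\ddc(\eta\psi_\sigma-\varphi)>\theta+\theta_D-\e\om
\end{equation}
on that set. The same holds on $\mathcal U$ by \eqref{e:tangent}. It therefore holds in all directions over a neighbourhood of $D$, and it holds everywhere once a suitable $\chi\om$ is subtracted on the right.

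Now define
$$h=\|s_D\|^2e^{\eta\psi_\sigma-\varphi}\,\om_m.$$
In ordinary coordinates $|x|^2|dx^{1/m}|^2=m^{-2}|x|^{2/m}|dx|^2$. So $h$ is continuous on $Y$ and satisfies (a). By \eqref{e:gauss} and \eqref{e:all}, (b) holds off the discrete set where $f$ meets $D$ or $f'$ vanishes. It extends across that set because $\log\|f'\|_h$ is locally bounded above.
\end{proof}

From now on $X$ is a minimal surface of general type satisfying Infinito. Let $\pi:Y\to X$ be a sequence of blow-ups over the singular points of $Z$ such that $D=\pi^{-1}(Z)$, with its reduced structure, has simple normal crossings. It contains every non-constant entire curve in $Y$. We identify a disc not contained in $Z$ with its lift to $Y$.

The class $K_X$ is pulled back from an ample class on the canonical model, so it has a smooth semi-positive representative $\theta_X$. Moreover
\begin{equation}\label{e:K}
K_Y=\pi^*K_X+E_0=H+E,
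\end{equation}
where $E_0$ is effective and $\pi$-exceptional, $H$ is an ample $\mathbb Q$-divisor, and $E$ is an effective $\mathbb Q$-divisor contracted in the canonical model. The components of $E$ are rational, so $E$ is supported in $D$.

\begin{cor}\label{c:schottky}
Schottky's inequality holds on $Y$ modulo $D$, and on $X$ modulo $Z$. Consequently part (a) of the Main Theorem holds.
\end{cor}
\begin{proof}
Choose $\e$ in \ref{p:main} so that $H-\e\om$ is ample, and apply \ref{p:schottky} to $\theta-\e\om$. The inequality descends to $X$ because $\pi$ is Lipschitz. Now apply \ref{c:alg} and \ref{p:order}.
\end{proof}

Feed this back into \eqref{e:landau}, with $r=1/3$ and $R=1/2$. Both error terms are then small multiples of $\ell$, up to a constant. So for every $\e>0$ there are a pseudo-metric $h$ satisfying \ref{p:main}(a) and a constant $M$ such that every non-constant disc centred off $D$ satisfies, for some $r'\in(1/3,1/2)$,
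\begin{equation}\label{e:sharp}
\log\|f'(0)\|_h+T_\theta(r')\leq\e\,\ell(f(0))+M .
\end{equation}

\subsection{Rational and elliptic curves}

Let $p$ be a smooth point of $Z$, lying on the component $C$, and let $\kappa=K_X\cdot C$. Fix coordinates $(x,y)$ centred at $p$ with $Z=\{x=0\}$, and a bidisc $U$ about $p$ which is relatively compact in the chart. There $\pi$ is an isomorphism and $\ell=\log(1/|x|)+O(1)$. All estimates concern centres in a smaller neighbourhood of $p$.

\begin{prop}\label{p:normal}
If $\kappa>0$, then $|(x\circ f)'(0)|\ll1$.
\end{prop}
\begin{proof}
Put $\xi=(x\circ f)'(0)$ and suppose $|\xi|\geq1$. We compute characteristics on $Y$, and begin by moving the centre so that $\ell$ is controlled by them.

Let $\tau=T(1/8)$. By \ref{l:small}, on a disc of radius $\rho=ce^{-2\tau}$ we have $\|f'\|\ll1/\rho$, and $f$ takes values in $U$. By Cauchy's estimate, $(x\circ f)'$ differs from $\xi$ by at most $1/2$ on $|z|\leq\sigma$, where $\sigma=c'\rho^2$. So $|x\circ f|\geq\sigma/2$ at one of the points $z_0=\pm\sigma$.

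Put $g(z)=f(z_0+z/2)$, and write $T^g$ for its characteristic. The region $|z|\leq3\sigma$ contributes $O(1)$ to $\tau$, and outside it $|z-z_0|\leq\frac43|z|$. Hence $\tau\leq T^g(1/3)+O(1)$, and
$$\ell(g(0))\leq4T^g(1/3)+O(1),\qquad|(x\circ g)'(0)|\geq|\xi|/4.$$
As $\kappa>0$, the divisor $E$ of \eqref{e:K} misses $\overline U$, so $T^g_\theta\geq cT^g-O(1)$ by \eqref{e:jensen}. Now \eqref{e:sharp} and \ref{p:main}(a) give
$$\log|\xi|+cT^g(1/3)\leq2\e\,\ell(g(0))+M\leq8\e T^g(1/3)+M'.$$
The constant $c$ does not depend on $\e$, so we may take $\e=c/8$.
\end{proof}

Lower bounds for $L$ come from the deformation lemma.

\begin{lem}\label{l:lower}
If $C$ is elliptic then $L\gg\sqrt{\log(1/|x|)}$. If $C$ is rational then $L\gg|x|^{-c}$ for some $c>0$, and $c=1/(\kappa+2)$ will do if its normalisation is immersed.
\end{lem}
\begin{proof}
Parametrise $C$ by an entire curve $[\Theta]$ which is immersive at $0$ and takes $0$ to $p$. The lift $\Theta:\bc\to\hat X\setminus0$ is given by polynomials in the rational case. In the elliptic case it is given by theta functions, so that $\log^+|\Theta(z)|\ll1+|z|^2$.

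Apply \ref{l:lift}, with $q=\Theta(0)$, to $F(z,\zeta)=\Theta(z)$ and $\xi=\zeta\xi_0$ on the domain $|\zeta|<c(1+|\Theta(z)|)^{-b}$. For a general unit vector $\xi_0$ the resulting map $[G]$ is a local isomorphism at $(0,0)$, taking $\zeta=0$ to $C$. Thus $|\zeta|\asymp|x|$ there, and the slices $\zeta=\mathrm{const}$ are discs of the required size.

An immersion of $\bp^1$ extends to a local isomorphism from a surface containing $\bp^1$ with self-intersection $-\kappa-2$. By Grauert, \cite{Gr}, this curve has a neighbourhood isomorphic to one of the zero section of $\mathcal O(-\kappa-2)$. We may then use instead the domain $|\zeta|<c(1+|z|)^{-\kappa-2}$.
\end{proof}

We prove the upper bounds by contradiction, using a sequence of discs $f_k$ with $\|f_k'(0)\|\to\infty$. By \eqref{e:poly} the centres approach $C$. After passing to a subsequence and moving $p$, we may suppose that they tend to $p$. Let $\rho_k$ be the largest radius with $f_k(\D(\rho_k))\subset U$. Cauchy's estimate gives
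\begin{equation}\label{e:rho}
\|f_k'(0)\|\ll1/\rho_k .
\end{equation}

\begin{lem}\label{l:bubble}
Suppose that the area of $f_k$ on $\D(\sqrt{\rho_k})$ is bounded. Then $C$ is rational, and along a subsequence $T_{\theta_X}(1/3)\geq(\kappa-o(1))\log(1/\rho_k)$.
\end{lem}
\begin{proof}
The maps $f_k(\rho_kz)$ to $X$ have bounded area on discs exhausting $\bc$. By Gromov's compactness theorem, \cite{G}, a subsequence converges to a map from $\bc$ of finite area together with finitely many trees of bubbles. Each non-constant component of the limit covers a rational curve, and so a component of $Z$.

The images of the closed unit disc subconverge to a connected subset of the image of the limit. This subset contains $p$ and a point of $\partial U$. So $p$ lies on a non-constant component, which must cover $C$. Hence, given $\e>0$, there is an $M$ such that $\int_{\D(M\rho_k)}f_k^*\theta_X\geq\kappa-\e$ for large $k$. Since $\theta_X\geq0$, the bound follows on integrating.
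\end{proof}

\begin{prop}\label{p:rational}
If $C$ is rational, part (d) of the Main Theorem holds.
\end{prop}
\begin{proof}
By \ref{l:lower} only the upper bound remains. If it fails, there is a sequence as above with
$$\liminf\frac{\log\|f_k'(0)\|}{\ell_k}>\frac1{\kappa+1},\qquad\ell_k=\ell(f_k(0))\to\infty .$$
Then $\log(1/\rho_k)\gg\ell_k$. So \ref{l:bubble} applies, by \eqref{e:area} and Schottky's inequality.

The centres are bounded away from $E_0$, whence $T_\theta(r')\geq T_{\theta_X}(1/3)-O(1)$. By \ref{p:main}(a), $\log\|f_k'(0)\|_h\geq\log\|f_k'(0)\|-\ell_k-O(1)$. Substituting these in \eqref{e:sharp}, and using \eqref{e:rho}, we find
$$(1+\kappa-o(1))\log\|f_k'(0)\|\leq(1+\e)\ell_k+O(1).$$
For small $\e$ this is a contradiction.
\end{proof}

\begin{prop}\label{p:elliptic}
If $C$ is elliptic, then $L\asymp\sqrt{\log(1/|x|)}$.
\end{prop}
\begin{proof}
Again only the upper bound remains. Suppose that $\|f_k'(0)\|^2/\ell(f_k(0))\to\infty$. We work on $Y$, and let $A_k$ be the area of $f_k$ on $\D(1/4)$. By \ref{l:bubble}, $A_k\to\infty$.

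An automorphism of $\D$ which takes a point $z\in\D(1/4)$ to $0$ takes $\D(1/4)$ into $\D(8/17)$. Schottky's inequality centred at $z$ therefore gives $A_k\ll\ell(f_k(z))$, that is,
\begin{equation}\label{e:close}
\dist(f_k(z),D)\ll e^{-cA_k}\qquad(|z|<1/4).
\end{equation}

Choose the coordinate $y$ so that $dy$ restricts to a holomorphic $1$-form on the proper transform of $C$. Extend this form by zero to the other components of $D$. Its local primitives extend to holomorphic functions $y_a$ on small open sets of $Y$. Near $D$, each difference $y_a-y_b$ is a constant plus a holomorphic function $e_{ab}$ vanishing on $D$. For a partition of unity $\chi_b$, the forms $d(y_a-\sum_b\chi_be_{ab})$ patch to a smooth closed form $\alpha$ near $D$. Its $(0,1)$ part is $O(\dist(\cdot,D))$, and at points of $U$ close to $D$ we have $|dy|\ll|\alpha|+|dx|$.

Write $f_k^*\alpha=d\phi_k$ on $\D(1/4)$. Then $\int|d\phi_k|^2\ll A_k$, while $\int|\bar\partial\phi_k|^2\to0$ by \eqref{e:close}. Subtracting the Cauchy transform of $\bar\partial\phi_k$, we see that $\phi_k$ is a holomorphic function plus one whose Dirichlet integral tends to $0$. The squared modulus of a holomorphic derivative is subharmonic, so
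\begin{equation}\label{e:dirichlet}
\int_{\D(2\rho_k)}|d\phi_k|^2\ll\rho_k^2A_k+o(1).
\end{equation}

Let $\Omega_k=\D(2\rho_k)\cap f_k^{-1}(U)$. We claim that the area of $f_k$ on $\Omega_k$ is bounded below. The image of $\D(\rho_k)$ runs from near $p$ to $\partial U$, so it contains the centres of two disjoint balls in $U$ of a fixed radius $2\sigma$. Suppose that for some $t\in[\rho_k,2\rho_k]$ the image of $|z|=t$ misses one of the concentric balls of radius $\sigma$. Then the claim follows from Lelong's inequality in that ball. Otherwise each of these circles has length at least $\sigma$ in $U$, and the claim follows from Cauchy--Schwarz.

The $x$ direction contributes nothing to this area in the limit. Indeed, let $\chi$ be the product of a fixed cut-off on $\D(1/4)$ with the pull-back of a fixed cut-off on the chart, chosen so that $\chi=1$ on $\Omega_k$. Integration by parts and \eqref{e:close} give
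$$\int\chi^2|d(x\circ f_k)|^2\ll\int|x\circ f_k|^2|d\chi|^2\ll e^{-2cA_k}(1+A_k)\to0.$$
Consequently the left hand side of \eqref{e:dirichlet} is bounded below. So
$$\|f_k'(0)\|^2\ll\rho_k^{-2}\ll A_k\ll\ell(f_k(0)),$$
contrary to our supposition.
\end{proof}

\subsection{Cycles of rational curves}

Suppose now that the connected component $Z_0$ of $Z$ containing $C$ is a cycle. By this we mean a nodal curve with rational components whose dual graph is a circle, so a rational curve with one node is allowed. Number the components periodically around the cycle as $C_j$, $j\in\bz$, with $C_0=C$, and put $k_j=K_X\cdot C_j+2\geq2$. Not all $k_j$ equal $2$, since otherwise $K_X\cdot Z_0=Z_0^2=0$, against the index theorem. The periodic continued fractions
$$w_j=k_j-\cfrac1{k_{j+1}-\cfrac1{k_{j+2}-\cdots}},\qquad
w_j'=k_j-\cfrac1{k_{j-1}-\cfrac1{k_{j-2}-\cdots}}$$
are therefore quadratic irrationals in $(k_j-1,k_j)$.

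\begin{prop}\label{p:cusp}
Near $p$ we have $L\asymp|x|^{-1/w}$, where $w=\min\{w_0,w_0'\}$.
\end{prop}
\begin{proof}
The cycle contracts to a cusp singularity. By Laufer, \cite{La}, such a singularity is determined by its weighted dual graph. So a neighbourhood of $Z_0$ is given by Hirzebruch's model, \cite[\S2]{H}, which is as follows.

Glue copies of $\bc^2$, with coordinates $(x_j,y_j)$, by
$$x_{j+1}=1/y_j,\qquad y_{j+1}=x_jy_j^{k_j}.$$
The result contains an infinite chain of rational curves, which we again call $C_j$, with $C_j=\{x_j=0\}$ and $C_{j-1}=\{y_j=0\}$ in the $j$th chart. Put
$$u=\log|x_0|+w_0\log|y_0|,\qquad u'=\log|x_0|+\frac1{w'_{-1}}\log|y_0| .$$
In the $j$th chart $u=\mu_j\log|x_j|+\mu_{j-1}\log|y_j|$, where $\mu_0=1$ and $\mu_{j-1}=w_j\mu_j$. Likewise $u'$ has coefficients $\mu_j'$, where $\mu'_0=1$ and $\mu'_{j+1}=w_j'\mu'_j$. In particular,
\begin{equation}\label{e:mu}
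\max\{\mu_j,\mu_j'\}\geq w\qquad(j\neq0).
\end{equation}
The sets $\tilde V=\{u<0,\ u'<0,\ uu'>M\}$ contain the chain. They are infinite cyclic covers of a fundamental system of neighbourhoods $V$ of $Z_0$. Fix such a $V$ whose boundary misses $Z$. Near a lift of $p$ we have $|x_0|\asymp|x|$ and $|y_0|\asymp1$.

For the lower bound we may suppose, reversing the numbering if need be, that $w=w_0$. Fix $x_0$, and let $y_0$ range over $|y_0|<|ex_0|^{-1/w}$. There $u\leq-1$, while $u'\to-\infty$ uniformly as $x_0\to0$. So this disc lies in $\tilde V$ for small $x_0$, and $L\gg|x|^{-1/w}$.

For the upper bound we first localise. If $|z|\leq1/2$ and $f(z)\in\partial V$, then Schottky's inequality and \ref{l:small} bound $f'$ on a disc of fixed radius about $z$. Hence there is a fixed $r_0>0$ such that $f(\D(r_0))\subset V$ whenever $f(0)$ is near $p$. It therefore suffices to treat discs $g:\D\to\tilde V$.

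The functions $u\circ g$ and $u'\circ g$ are negative and subharmonic. They are harmonic except at the points $a$ where $g$ meets the chain, and there they have logarithmic poles, of weights $m_a$ and $m_a'$ say. The pair $(m_a,m_a')$ is a non-empty sum of pairs $(\mu_j,\mu_j')$. So $\max\{m_a,m_a'\}$ is always at least $1$, and by \eqref{e:mu} it is at least $w$ whenever $m_a\neq m_a'$.

Put $s_a=\log(1/|a|)$ and
$$\Lambda=\max\{-u(g(0)),-u'(g(0))\}=\log(1/|x|)+O(1).$$
By the Riesz decomposition, $u\circ g$ is the sum of a non-positive harmonic function and $\sum m_a\log|(z-a)/(1-\bar az)|$, and similarly for $u'\circ g$. Evaluating at $0$ gives $\sum m_as_a\leq\Lambda$ and $\sum m'_as_a\leq\Lambda$. Thus $s_a\leq\Lambda$ always, and $s_a\leq\Lambda/w$ whenever $m_a\neq m_a'$.

At the origin the harmonic terms have gradient at most $2\Lambda$, by Harnack's inequality, and the logarithm attached to $a$ has gradient $2\sinh s_a$. Since $\sinh(s)/s$ increases,
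$$|\nabla(u-u')\circ g|(0)\leq4\Lambda+2\sum_a|m_a-m'_a|\sinh s_a\leq4\Lambda+4w\sinh(\Lambda/w),$$
and in the same way $|\nabla(u\circ g)|(0)\leq2\Lambda+2\sinh\Lambda$. Now $u-u'$ is a positive multiple of $\log|y_0|$. So the first bound gives $|(y_0\circ g)'(0)|\ll|x|^{-1/w}$, and the two together give $|(x_0\circ g)'(0)|\ll1$.
\end{proof}

The proof shows that, when $w=w_0$, the Kobayashi length of $\partial/\partial y_0$ at $(x_0,y_0)=(t,1)$ is comparable to $|t|^{1/w}$. So the supremum in \ref{d:wedge} need not be attained. It remains to see that such cycles occur.

\begin{ex}\label{e:cusp}
Every periodic sequence of integers $k_j\geq2$, not all equal to $2$, comes from a cycle which is a connected component of $Z$ on a minimal surface of general type satisfying Infinito. For $k_0=\kappa+2$ fixed, the resulting numbers $w$ are dense in $[\kappa+1,\kappa+2]$.
\end{ex}
\begin{proof}
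Isolated singularities are algebraic, \cite{A}. So there is a projective surface $S$ whose only singularity is the cusp with the given sequence. Let $B$ be a product of two curves of genus $2$. Choose finite maps from $S$ and $B$ to $\bp^2$, and compose the second with a general automorphism of $\bp^2$. Then $S\times_{\bp^2}B$ is \'etale over $S$ above the cusp, and it is smooth elsewhere by Kleiman's transversality theorem, \cite{K}.

Let $X$ be the minimal resolution of one of its components. It is generically finite over $B$, hence of general type. As $B$ is hyperbolic, every non-constant entire curve in $X$ lies in the exceptional cycles, so these constitute $Z$. Their components have canonical degree $k_j-2\geq0$, so $X$ is minimal.

Finally, an irrational number in $(\kappa+1,\kappa+2)$ has a continued fraction of the above form, with entries $k_0=\kappa+2,k_1,k_2,\dots$ all at least $2$. Take as period a long initial segment of these followed by one very large entry. Then $w_0$ is close to the given number, and $w_0'$ is close to $\kappa+2$, so that $w=w_0$.
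\end{proof}

\end{document}
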